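# A sextic hypersurface with Hilbert–Kunz multiplicity (9 + 12 log 2)/5

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Das, Landsittel and Pham that a homogeneous primary ideal in a normal standard graded domain can have transcendental Hilbert–Kunz multiplicity. The proof works over every field of positive characteristic. It rests on a direct computation for one explicit sextic in six variables.

## 1. Introduction

Let $k$ be a field of characteristic $p>0$, and let $q$ run over the powers of $p$. Let $S$ be a standard graded $k$-algebra of dimension $d$, and let $I$ be a homogeneous $S_+$-primary ideal. Write $I^{[q]}$ for the ideal generated by the $q$th powers of the elements of $I$. By Monsky [Mo1], the Hilbert–Kunz multiplicity
$$e_{\rm HK}(I)=e_{\rm HK}(IS_{S_+})=\lim_{q\to\infty}q^{-d}\dim_k S/I^{[q]}$$
exists.

### Previous results

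Brenner [Br] showed that Hilbert–Kunz multiplicities can be irrational. Monsky [Mo2] showed that they can be transcendental, assuming a conjecture on the nodal cubic in characteristic two. I know of two unconditional proofs of transcendence.

* Das, Landsittel and Pham [DLP] proved that over every uncountable algebraically closed field of characteristic $p>2$, some homogeneous primary ideal in a normal standard graded domain has transcendental multiplicity. They compute a generalized Hilbert–Kunz multiplicity using unnodal Enriques surfaces, uniform asymptotics for volumes and two long symbolic integrations. They then apply Baker's theorem and Vraciu's reduction to ordinary multiplicities. The argument identifies neither the ideal nor its multiplicity.
* Truong [Tr] proved Monsky's conjecture. Combining it with Wüstholz's theorem on periods, he obtained an explicit seven-dimensional hypersurface over $\mathbb F_2$ with transcendental Hilbert–Kunz multiplicity and $F$-signature. This construction is specific to characteristic two.

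### Results

Put $T=k[x_0,x_1,y_0,y_1,z_0,z_1]$ and
$$f=(x_0y_0z_0)^2+(x_1y_1z_1)^2+(x_0^2+x_0x_1+x_1^2)(y_0^2+y_0y_1+y_1^2)(z_0^2+z_0z_1+z_1^2).$$
Let $R=T/(f)$ and $\mathfrak m=R_+$.

**Theorem 1.** *For every field $k$ of characteristic $p>0$, the ring $R$ is a five-dimensional domain and*
$$e_{\rm HK}(\mathfrak m)=\int_{[-1,1]^3}|ab+bc+ca|\,da\,db\,dc=\frac{9+12\log 2}{5}.$$

**Theorem 2.** *For every field $k$ of characteristic $p>0$, there are a normal standard graded $k$-domain $S$ and a homogeneous $S_+$-primary ideal $I$ such that $e_{\rm HK}(IS_{S_+})$ is transcendental.*

*Explicitly, for any sufficiently large power $r$ of $p$, one can take $S$ to be the $r$th Veronese subring of the normalization of $R$, and $I=(x_0^r,x_1^r,y_0^r,y_1^r,z_0^r,z_1^r)S$. Then*
$$e_{\rm HK}(IS_{S_+})=r^4\cdot\frac{9+12\log 2}{5}.$$

Theorem 2 contains the main theorem of [DLP]. Besides the short proof, what is new is the explicit example and value, and the removal of all hypotheses on $k$ and $p$.

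### Method and credit

The ring $R/\mathfrak m^{[q]}$ is the cokernel of multiplication by $f$ on $T/(x_0^q,\dots,z_1^q)$. Since $f$ is quadratic in each pair of variables, the surface $f=0$ in $(\mathbb P^1)^3$ has three involutions, each exchanging the two roots of a quadratic. A descent with these involutions shows that multiplication by $f$ is injective or surjective in almost every tridegree. Counting dimensions then gives the integral.

The proof uses standard facts about $(\mathbb P^1)^3$: intersection numbers, the cohomology of line bundles and Serre duality. Two standard facts of commutative algebra are stated in Section 5. The only arithmetic input is the transcendence of $\log 2$, due to Lindemann [Ba, Theorem 1.4]. No result of [DLP] or [Tr] is used.

Several ideas come from earlier work.

* Obtaining logarithms by integrating over a round nef cone is due to Küronya, Lozovanu and Maclean [KLM], building on Cutkosky [Cu].
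* In [DLP] this idea is brought to Hilbert–Kunz theory. That paper uses three genus one pencils with intersection form proportional to $ab+bc+ca$, and relates multigraded Frobenius cokernels to the cohomology of line bundles.
* Brenner [Br] used automorphisms of K3 surfaces to control effective divisors.
* The involutions of $(2,2,2)$ surfaces, or Wehler surfaces, and their action on line bundles are classical; see [CO].
* Computing Hilbert–Kunz functions through maximal rank of multiplication by $f$ appears in [BC].

## 2. A vanishing lemma

Extending $k$ does not change $\dim_k R/\mathfrak m^{[q]}$, and $R$ is a domain if $R\otimes_k\bar k$ is. So in Sections 2–4 we assume that $k$ is algebraically closed.

Grade $T$ by $\mathbb Z^3$, using the degrees in the pairs $x$, $y$, $z$. Then $f$ has degree $\delta=(2,2,2)$ and is symmetric in the three pairs. Let $P=(\mathbb P^1)^3$, and let $X\subset P$ be the surface $f=0$. For $\alpha=(a,b,c)\in\mathbb Z^3$ there is an exact sequence
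$$0\to\mathcal O_P(\alpha-\delta)\xrightarrow{\ f\ }\mathcal O_P(\alpha)\to\mathcal O_X(\alpha)\to0.\tag{1}$$
Put $Q(\alpha)=ab+bc+ca$, and note that
$$(a+1)(b+1)(c+1)-(a-1)(b-1)(c-1)=2Q(\alpha)+2.\tag{2}$$

Write $f=Az_0^2+Bz_0z_1+Cz_1^2$, where
$$B=(x_0^2+x_0x_1+x_1^2)(y_0^2+y_0y_1+y_1^2),\qquad A=B+(x_0y_0)^2,\qquad C=B+(x_1y_1)^2.$$
These three forms have no common zero on $\mathbb P^1\times\mathbb P^1$. Indeed, a common zero satisfies $x_0y_0=x_1y_1=0$, so it is $([1:0],[0:1])$ or $([0:1],[1:0])$, and $B\neq0$ at both points. By symmetry:

> $(*)$ $X$ contains no fibre of any of the three projections $P\to\mathbb P^1\times\mathbb P^1$.

**Lemma 3.** *The polynomial $f$ is irreducible. Hence $R$ is a domain and $X$ is integral.*

*Proof.* Let $g$ be an irreducible factor of $f$. It is homogeneous, say of degree $(a,b,c)$. If $c=0$, the nonempty surface $g=0$ is a union of fibres, contrary to $(*)$. So $c\geq1$, and likewise $a,b\ge1$.

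If $c=1$, then $g=Uz_0+Vz_1$ with $U,V$ of bidegree $(a,b)$. These forms have a common zero on $\mathbb P^1\times\mathbb P^1$, because the intersection number $2ab$ is positive. This again contradicts $(*)$. So $c=2$, and likewise $a=b=2$. ∎

**Lemma 4.** *There is an automorphism $\sigma$ of $X$ such that, for all integers $a,b,c$,*
$$\sigma^*\mathcal O_X(a,b,c)\cong\mathcal O_X(a+2c,\;b+2c,\;-c).$$

*Proof.* Using the equation $f=0$, define on $X$
$$z_0'=\frac{C}{z_0}=-\frac{Az_0+Bz_1}{z_1^2},\qquad z_1'=\frac{A}{z_1}=-\frac{Bz_0+Cz_1}{z_0^2}.$$
Each is regular both where $z_0\ne0$ and where $z_1\neq0$, so each is a global section of $\mathcal O_X(2,2,-1)$. They satisfy Vieta's identity, in indeterminates $t_0,t_1$:
$$At_0^2+Bt_0t_1+Ct_1^2=(z_1t_0-z_0t_1)(z_1't_0-z_0't_1).$$
Since $A,B,C$ have no common zero, neither do $z_0',z_1'$. Thus $\sigma(x,y,z)=(x,y,z')$ is a morphism $X\to X$. It exchanges the two roots of the quadratic, so $\sigma^2=\mathrm{id}$. By construction, $\sigma^*$ fixes $\mathcal O_X(1,0,0)$ and $\mathcal O_X(0,1,0)$, and sends $\mathcal O_X(0,0,1)$ to $\mathcal O_X(2,2,-1)$. ∎

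**Lemma 5.** *If $Q(\alpha)\ne0$ and $H^0(X,\mathcal O_X(\alpha))\neq0$, then $H^1(X,\mathcal O_X(\alpha))=0$.*

*Proof.* Since $X$ is integral, a nonzero section of $\mathcal O_X(\alpha)$ defines an effective divisor, possibly zero. Its degree with respect to the ample bundle $\mathcal O_X(1,1,1)$ is $4(a+b+c)$. Hence $a+b+c\ge0$, and we may argue by induction on $a+b+c$.

Suppose that some entry of $\alpha$ is negative. By symmetry we may assume $c<0$. Replace $\alpha$ by $(a+2c,b+2c,-c)$. This leaves $Q$ unchanged, and by Lemma 4 it preserves the dimensions of all cohomology groups. It lowers $a+b+c$ by $2|c|$, so the induction hypothesis applies.

Suppose instead that $a,b,c\ge0$. Then $H^1(P,\mathcal O_P(\alpha))=0$. Since $Q(\alpha)\neq0$, at most one entry of $\alpha$ is zero, so at most one entry of $\alpha-\delta$ is less than $-1$. The Künneth formula gives $H^2(P,\mathcal O_P(\alpha-\delta))=0$. Now (1) gives $H^1(X,\mathcal O_X(\alpha))=0$. ∎

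## 3. Maximal rank

Let $\alpha\in\mathbb Z^3$ have no zero entry, and let $j$ be the number of its negative entries. On $\mathbb P^1$, the bundles $\mathcal O(n)$ and $\mathcal O(n-2)$ have no $H^1$ if $n>0$, and no $H^0$ if $n<0$. By the Künneth formula, $\mathcal O_P(\alpha)$ and $\mathcal O_P(\alpha-\delta)$ therefore have no cohomology outside degree $j$. Let
$$\mu_\alpha:H^j(P,\mathcal O_P(\alpha-\delta))\longrightarrow H^j(P,\mathcal O_P(\alpha))$$
be multiplication by $f$.

**Proposition 6.** *If $\alpha$ has no zero entry and $Q(\alpha)\ne0$, then $\mu_\alpha$ is injective or surjective, and*
$$\dim\operatorname{coker}\mu_\alpha+\dim\operatorname{coker}\mu_{-\alpha}=2\,|Q(\alpha)+1|.$$

*Proof.* Since $\omega_P=\mathcal O_P(-\delta)$, Serre duality identifies $\mu_{-\alpha}$ with the transpose of $\mu_\alpha$. So we may assume $j\le1$.

If $j=0$, then $\mu_\alpha$ is injective. If $j=1$, then (1) gives
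$$\ker\mu_\alpha\cong H^0(X,\mathcal O_X(\alpha)),\qquad \operatorname{coker}\mu_\alpha\cong H^1(X,\mathcal O_X(\alpha)),$$
and one of these vanishes by Lemma 5. This proves the first assertion.

The left side of the formula equals $\dim\operatorname{coker}\mu_\alpha+\dim\ker\mu_\alpha$. By the first assertion, this is the absolute difference of the dimensions of the target and the source of $\mu_\alpha$. These dimensions are $(-1)^j(a+1)(b+1)(c+1)$ and $(-1)^j(a-1)(b-1)(c-1)$. Now apply (2). ∎

## 4. Proof of Theorem 1

### The graded pieces

Let $N=k[t_0,t_1]/(t_0^q,t_1^q)$. Then $N_n=0$ for $n\geq 2q-1$, and
$$N_n= H^0(\mathbb P^1,\mathcal O(n))\quad(n\le q-1),\qquad N_n\cong H^1(\mathbb P^1,\mathcal O(n-2q))\quad(n\ge q-1).\tag{3}$$
The first identification is clear. For the second, recall that $\bigoplus_m H^1(\mathbb P^1,\mathcal O(m))$ has the basis $t_0^{-u}t_1^{-v}$ with $u,v\ge1$. Polynomials act by multiplication, and a monomial with a nonnegative exponent is read as zero [Ha, III.5.1]. Division by $(t_0t_1)^q$ embeds $N$ in this module, $k[t_0,t_1]$-linearly. The embedding is surjective in degrees $n\geq q-1$, because $u+v=2q-n\le q+1$ forces $u,v\le q$.

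The ring $R/\mathfrak m^{[q]}$ is the cokernel of $f$ on
$$M=T/(x_0^q,\dots,z_1^q)=N\otimes_k N\otimes_k N.$$
It is concentrated in degrees in $[0,2q)^3$. Reduction modulo $2q$ gives a bijection $\alpha\mapsto\bar\alpha$ from the lattice points of $[-q,q)^3$ to those of $[0,2q)^3$. Put
$$G=\{\alpha=(a,b,c)\in\mathbb Z^3:\ 0<|a|,|b|,|c|<q,\ \ Q(\alpha)\neq0\}.$$

Let $\alpha\in G$. If $a>0$, then $\bar a=a$ and $\bar a-2$ are both at most $q-1$. If $a<0$, then $\bar a=a+2q$ and $\bar a-2$ are both at least $q-1$. The same holds for $b$ and $c$. Hence (3) and the Künneth formula identify the map $f:M_{\bar\alpha-\delta}\to M_{\bar\alpha}$ with $\mu_\alpha$, so
$$(R/\mathfrak m^{[q]})_{\bar\alpha}\cong\operatorname{coker}\mu_\alpha\qquad(\alpha\in G).\tag{4}$$

### The sum

Only $O(q^2)$ lattice points of $[-q,q)^3$ lie outside $G$. Indeed, when $ab\ne0$, the equation $Q(a,b,c)=0$ has at most one solution $c$.

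For every degree $\beta\in[0,2q)^3$ we have
$$\dim R_\beta=\dim T_\beta-\dim T_{\beta-\delta}=O(q^2).$$
This follows from (2) if $\beta$ has no zero entry, and from $\dim T_\beta\le4q^2$ otherwise. So the degrees not covered by (4) contribute $O(q^4)$ in total.

Since $G=-G$, Proposition 6 and (4) give
$$\dim_k R/\mathfrak m^{[q]}=\sum_{\alpha\in G}|Q(\alpha)+1|+O(q^4)=q^2\sum_{\alpha\in\mathbb Z^3\cap[-q,q)^3}|Q(\alpha/q)|+O(q^4).$$
After division by $q^5$, the main term is a Riemann sum. Therefore
$$e_{\rm HK}(\mathfrak m)=\int_{[-1,1]^3}|Q|.$$

### The integral

Each of $ab$, $bc$, $ca$ has integral zero over the cube. So $\int|Q|=2\int\max(Q,0)$. The two octants in which $a,b,c$ have the same sign each contribute $3/4$ to $\int\max(Q,0)$. By symmetry, each of the other six contributes
$$K=\int_{[0,1]^3}\max\bigl(uv-w(u+v),\,0\bigr)\,dw\,du\,dv=\int_{[0,1]^2}\frac{u^2v^2}{2(u+v)}\,du\,dv.$$
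Here the inner integration runs over $0\leq w\le uv/(u+v)$, an interval contained in $[0,1]$. Restricting to $v\le u$, doubling, and substituting $v=tu$ gives
$$K=\int_0^1u^4\,du\int_0^1\frac{t^2}{1+t}\,dt=\frac15\Bigl(\log2-\frac12\Bigr).$$
Hence
$$e_{\rm HK}(\mathfrak m)=2\Bigl(\frac32+6K\Bigr)=\frac{9+12\log2}{5}.$$
Together with Lemma 3, this proves Theorem 1. ∎

## 5. Proof of Theorem 2

Now let $k$ be any field of characteristic $p$. We use two standard facts about a standard graded $k$-domain $D$ of dimension $d$.

* **(a)** The normalization of $D$ is an $\mathbb N$-graded ring containing $D$ as a graded subring, and it is a finitely generated $D$-module [HS, §§2.3 and 4.6].
* **(b)** If $J$ is a homogeneous $D_+$-primary ideal and $E$ is a finitely generated $D$-module, then $q^{-d}\dim_k E/J^{[q]}E$ tends to $\operatorname{rank}(E)\,e_{\rm HK}(J)$. See [Mo1] or [Hu, §3].

Let $R'$ be the normalization of $R$. The finite-dimensional $\bar k$-algebra $R'_0\otimes_k\bar k$ lies in a localization of $R\otimes_k\bar k$, which is a domain by Lemma 3. So it equals $\bar k$, and $R'_0=k$.

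Choose finitely many homogeneous generators of the $R$-module $R'$, and let $r$ be a power of $p$ at least as large as all their degrees. Put
$$S=\bigoplus_{i\ge0}R'_{ir},\qquad I=(x_0^r,x_1^r,y_0^r,y_1^r,z_0^r,z_1^r)S,$$
with grading $S_i=R'_{ir}$. By the choice of $r$, we have $R'_{n+1}=R_1R'_n$ for $n\ge r$. Hence $S_{i+1}=S_1S_i$ for $i\geq 1$, and $S$ is a standard graded $k$-domain.

As an $S$-module, $R'$ is the direct sum of the modules $E_l=\bigoplus_{i\geq0}R'_{l+ir}$ for $0\le l<r$, with $E_0=S$. Each $E_l$ contains $x_0^l\neq0$, and multiplication by $x_0^{r-l}$ embeds it in $S$. So $R'$ is a finitely generated $S$-module of rank $r$, and $\dim S=5$.

Since $S$ is a direct summand of $R'$, we have $S=R'\cap\operatorname{Frac}(S)$, so $S$ is normal. Also, $S/I$ is a direct summand of the finite-dimensional space $R'/\mathfrak m^{[r]}R'$, so $I$ is $S_+$-primary.

Finally, $I^{[q]}R'=\mathfrak m^{[rq]}R'$. Apply (b) to $R'$, first as an $S$-module of rank $r$ and then as an $R$-module of rank one:
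$$r\,e_{\rm HK}(I)=\lim_{q\to\infty}\frac{\dim_k R'/\mathfrak m^{[rq]}R'}{q^5}=r^5\,e_{\rm HK}(\mathfrak m).$$
By Theorem 1, $e_{\rm HK}(I)=r^4(9+12\log2)/5$. This number is transcendental because $\log 2$ is. ∎
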